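\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\T}{\mathbb T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\m}{\mathfrak m}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\w}{\mathbf w}
\newcommand{\p}{\mathbf p}
\newcommand{\al}{\boldsymbol\alpha}
\newcommand{\be}{\boldsymbol\beta}
\newcommand{\ga}{\boldsymbol\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{\underline\lambda}
\newcommand{\SpinC}{\mathrm{Spin}^c}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\lr}[1]{\langle #1\rangle}

\title{Link Floer homology and surgeries over the integers}
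\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a framed link in a closed, oriented three-manifold $Y$. We describe the Heegaard Floer homology of the surgery on $L$, with coefficients in $\Z$ and in every $\SpinC$ structure, in terms of the link Floer complexes of $L$ and its sublinks. No homological hypothesis is placed on $Y$, on $L$, or on the framing. This extends the mapping cone formula of Ozsv\'ath and Szab\'o, and removes the restriction to $\Z/2\Z$ coefficients from the link surgery formula.
\end{abstract}

\maketitle

\section{Introduction}

Heegaard Floer homology \cite{OSdisk} is defined over the integers, and so is the basic formula for computing it on surgeries. Let $K$ be a knot in an integral homology sphere $Y$. Ozsv\'ath and Szab\'o \cite[Theorem 1.1]{OSint} show that, for $n\neq0$, the group $HF^+(Y_n(K))$ is the homology of a mapping cone built from the knot Floer complex of \cite{OSknot,Ras}. The inclusions of the summands of its target induce the maps of the surgery cobordism. They also treat null-homologous knots in torsion $\SpinC$ structures and, in \cite{OSrat}, rational surgeries and rationally null-homologous knots. Non-torsion $\SpinC$ structures are considered by Du \cite{Du}.

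To reach all three-manifolds one must pass from knots to links. Manolescu and Ozsv\'ath \cite{MO} did this for links in homology spheres, and Zemke \cite{Zem} for arbitrary framed links in arbitrary closed three-manifolds. Both theorems are proved with coefficients in $\Z/2\Z$, so they do not determine the integral or the rational groups. The recent survey \cite{Man} records that the link surgery formula has been proved only in that setting. In this paper we prove it over $\Z$, for all framed links. Signs are taken from the canonical orientations of Abouzaid and Manolescu \cite{AM}.

To state the result, consider the rings
\[
E_0=\Z[\cU,\cV]\qquad\text{and}\qquad E_1=\Z[U,T,T^{-1}].
\]
Both are algebras over $\Z[U]$, where $U=\cU\cV$ in $E_0$. There are two homomorphisms $\sigma,\tau\colon E_0\to E_1$, given by
\[
\sigma(\cU)=UT^{-1},\quad \sigma(\cV)=T,\qquad\quad \tau(\cU)=T^{-1},\quad \tau(\cV)=UT.
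\]
Let $L=K_1\cup\dots\cup K_\ell$ be an oriented link in $Y$ with framing $\Lambda$, and put $\cR=\Z[[U_1,\dots,U_\ell]]$. For $\eps\in\{0,1\}^\ell$, let $A_\eps$ be the link Floer complex of the sublink $\{K_i\mid\eps_i=0\}$ over the ring $E_{\eps_1}\otimes\dots\otimes E_{\eps_\ell}$, completed with respect to $U_1,\dots,U_\ell$. Each component with $\eps_i=1$ leaves behind a free basepoint, and the variable $T_i$ twists the coefficients by its homology class.

Suppose $\eps<\eps'$, and let $o$ be a choice of $\sigma$ or $\tau$ for each coordinate in which they differ. Signed counts of holomorphic polygons give a map $D^o_{\eps,\eps'}\colon A_\eps\to A_{\eps'}$, which is semilinear with respect to the ring homomorphism specified by $o$. Let
\[
\X(L,\Lambda)=\bigoplus_{\eps\in\{0,1\}^\ell}A_\eps,\qquad D=\partial+\sum_{\eps<\eps'}\sum_o D^o_{\eps,\eps'}.
\]
The maps, with their signs, are defined in Section~\ref{sec:proof}.

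\begin{theorem}\label{thm:main}
Let $Y$ be a closed, connected, oriented three-manifold, and let $(L,\Lambda)$ be any framed link in $Y$. Then $D^2=0$, and the following hold.
\begin{enumerate}
\item $\X=\X(L,\Lambda)$ is chain homotopy equivalent over $\cR$ to the completed, $\ell$-pointed Heegaard Floer complex of $Y_\Lambda(L)$ with coefficients in $\Z$. The equivalence respects splittings of both sides indexed by $\SpinC(Y_\Lambda(L))$.
\item Put $U=U_1$ and $\mathcal T^+=\Z[U,U^{-1}]/U\Z[U]$. The homology groups of $\X$, $\X\otimes_{\Z[[U]]}\mathcal T^+$ and $\X/U\X$ are, respectively, the completed $HF^-$, the $HF^+$ and the $\widehat{HF}$ of $Y_\Lambda(L)$, with coefficients in $\Z$.
\item The inclusion $A_{(1,\dots,1)}\to\X$ corresponds, up to sign and homotopy, to the composite of the two-handle maps of the surgery cobordism.
\end{enumerate}
\end{theorem}

When $\ell=1$ and $Y$ is a homology sphere, $A_0\otimes\mathcal T^+$ and $A_1\otimes\mathcal T^+$ are the complexes $\mathbb A^+$ and $\mathbb B^+$ of \cite{OSint}. The two edge maps play the roles of $v^+$ and $h^+$; compare \cite[Section 1.2]{Zem}. In \cite{OSint} the sign of $h^+$ is ambiguous, which is harmless for non-zero surgeries in homology spheres. In general this sign affects the homology (see Section~\ref{sec:examples}), and our construction specifies it.

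The shape of the complex is due to Zemke \cite{Zem}. We take from his work the three curves in the torus, the modules $E_0$ and $E_1$, the maps $\sigma$ and $\tau$, the $U$-adic completion, and the plan of resolving one component at a time. The homological algebra in Subsection~\ref{subsec:completion} is that of \cite[Lemma 4.2]{OSbr}. What we add is a proof of the underlying exact triangle in which no sign has to be computed. The usual proofs of such triangles cancel infinite families of holomorphic triangles in pairs. We avoid these families by making two of the auxiliary Lagrangians disjoint. We then deduce the necessary counts of quadrilaterals from associativity and positivity of domains. We do not discuss absolute gradings or naturality, and we do not give an integral version of the grid diagram algorithm of \cite{MO}.

Section~\ref{sec:review} collects the results we quote and sets up the Heegaard diagrams. Section~\ref{sec:exact} proves the exact triangle. Section~\ref{sec:proof} constructs $\X(L,\Lambda)$ and proves Theorem~\ref{thm:main}. Section~\ref{sec:examples} contains two examples.

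\section{Review and preliminaries}\label{sec:review}

\subsection{Chain complexes}\label{subsec:complexes}

All complexes are $\Z/2\Z$-graded, and odd chain maps anticommute with the differentials. The phrase ``up to sign'' allows a sign which depends on the parity. We use two elementary facts.

First, suppose that a complex has a finite filtration which splits as a filtration of modules, and whose quotients are contractible. Then the complex is contractible.

Second, suppose that a complex is the completion of a free $\cR$-module, and is acyclic modulo $(U_1,\dots,U_\ell)$. Then it is contractible. Indeed, a contraction over $\Z$ lifts to a map $H$ for which $\partial H+H\partial$ is invertible.

\subsection{Heegaard Floer complexes}\label{subsec:HF}

Let $\Sigma$ be a closed, oriented surface of genus $g$ with basepoints $\w=(w_1,\dots,w_\ell)$. An \emph{attaching system} $\ga$ consists of $d=g+\ell-1$ disjoint curves whose complement has $\ell$ planar components, each containing one basepoint. We give the torus $\T_\gamma\subset\mathrm{Sym}^d(\Sigma)$ the Lie group Pin structure, as in \cite{AM}. We also orient it; reversing this orientation only shifts the parity. Homotopy classes of polygons are identified with their domains, and $\mu$ is the Maslov index. We quote the following three facts.

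\medskip\noindent\textbf{(F1) Signed counts.} Let $\ga^0,\dots,\ga^k$ be attaching systems in general position. Each class $\psi$ of polygons with inputs $\x_1,\dots,\x_k$, output $\y$ and $\mu(\psi)=2-k$ has a signed count $\#\psi\in\Z$. This count vanishes unless $\psi\geq0$. It is $\pm1$ if $\psi$ is an embedded bigon, or a disjoint union of $d$ embedded triangles, with convex corners. The resulting operations $\m_k$ satisfy the $A_\infty$ relations
\begin{equation}\label{eq:Ainf}
\sum_{j,\,r}(-1)^{|a_1|+\dots+|a_j|-j}\,\m\bigl(a_1,\dots,a_j,\m(a_{j+1},\dots,a_{j+r}),\dots,a_k\bigr)=0,
\end{equation}
one homotopy class at a time. See \cite[Section 4]{OSbr} and \cite{Per} for the moduli spaces, and \cite[Sections 11--12]{Sei} and \cite[Section 3]{AM} for the signs. The only additional terms occur for $k=1$. They are the boundary degenerations whose domains are the components of $\Sigma-\ga^0$ and of $\Sigma-\ga^1$. The two such terms containing $w_i$ cancel, by \cite[Proposition 7.4]{AM} and the discussion following it.

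\medskip\noindent\textbf{(F2) Basepoints.} Consider the complex over $\cR$ of a weakly admissible $\ell$-pointed diagram, in which a disk has weight $\prod U_i^{n_{w_i}}$. Over $\Z[[U_1]]$, it is chain homotopy equivalent to the completed complex of a singly pointed diagram for the same manifold. This is the integral version, in \cite[Section 7]{AM}, of \cite[Theorem 4.4]{OSlink}. The proof reduces by Heegaard moves to an index zero/three stabilization, which replaces the complex by the mapping cone of the difference of two $U$ variables. We use (F2) only to deduce part (2) of Theorem~\ref{thm:main} from part (1).

\medskip\noindent\textbf{(F3) Connected sums of $S^1\times S^2$.} Take a weakly admissible $\ell$-pointed diagram for $\#^k(S^1\times S^2)$, and set all $U_i=0$. In the torsion $\SpinC$ structure, the homology is free of rank $2^{k+\ell-1}$. Indeed, it is independent of the diagram, by the invariance of sutured Floer homology over $\Z$ \cite{AM}. In the standard diagram the differential vanishes, because the two bigons between a curve and a small translate of it have opposite signs.

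\subsection{Diagrams for framed links}\label{subsec:diagrams}

We begin in the torus $\R^2/\Z^2$, with coordinates $(x,h)$. Fix a small $\eta>0$, let $\rho(h)=\frac23\sin2\pi(h-\eta)$, and define
\begin{align*}
\beta_\lambda&=\{h=0\},&\beta_0&=\{x=\rho(h)\},&\beta_1&=\{x=\tfrac12\},\\
K&=\{h=\tfrac12\},&\beta_0'&=\{x=0\},&\beta_1'&=\{x=\tfrac12-\rho(h)\}.
\end{align*}
The subscript of a $\beta$ curve is its \emph{kind}, and we order the kinds by $\lambda<0<1$. Curves of kinds $0$ and $1$ are called \emph{vertical}. The primed pair is the image of $(\beta_0,\beta_1)$ under the shear $(x,h)\mapsto(x-\rho(h),h)$. It is needed only in Section~\ref{sec:exact}.

Put $w=(-\frac1{10},\frac12)$ and $z=(\frac1{10},\frac12)$, and let
\[
N=[-\tfrac15,\tfrac15]\times[\tfrac12-2\eta,\tfrac12+2\eta].
\]
The curves $\beta_0$ and $\beta_0'$ cross once in $N$, and each separates $w$ from $z$ there. They cut $N$ into four \emph{quadrants}. No other $\beta$ curve meets $N$. Let $\Delta$ be a tiny disk centered at $(-\frac14,\frac12+\eta)$. No $\beta$ curve separates $\Delta$ from $w$.

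The curves meet as follows.
\begin{itemize}
\item $\beta_\lambda$ meets each vertical curve once.
\item $\beta_1$ and $\beta_0'$ are disjoint.
\item $\beta_0$ meets $\beta_0'$ in two points, joined by two embedded bigons which miss $w$ and $z$. One bigon meets $K$, and the other meets $\beta_\lambda$. The same holds for $\beta_1$ and $\beta_1'$.
\item $\beta_0$ meets $\beta_1$ in four points. The two with $\rho=\frac12$ have \emph{type} $\sigma$. They are joined by two immersed bigons, which miss $w$. The two with $\rho=-\frac12$ have \emph{type} $\tau$, and their two bigons miss $z$. The same holds for $\beta'_0$ and $\beta_1'$.
\end{itemize}
Orient the torus so that, for the ordered pair $(\beta_0,\beta_1)$, the first point of type $\sigma$ above $\beta_\lambda$ is the input of its bigons. The half turn about $(0,\eta)$ shows that the first point of type $\tau$ below $\beta_\lambda$ is then also an input.

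Now choose a Heegaard splitting of $Y$ whose $\beta$ handlebody is the boundary connected sum of neighborhoods of the $K_i$ with another handlebody. The Heegaard surface $\Sigma$ contains a punctured torus $S_i$ for each $K_i$. Identify $S_i$ with the complement of $\Delta$ in $\R^2/\Z^2$, so that vertical curves are meridians and $K$ is the oriented framing curve. By reversing $h$ if necessary, we can match the orientations. This gives $w_i,z_i,N_i\subset S_i$.

Let $c_1,\dots,c_{g-1}$ consist of compressing curves for the other handlebody, together with curves parallel to $\partial S_i$ for $i\geq2$. We refer to the $S_i$, and to annular neighborhoods of the $c_j$, as \emph{slots}.

A \emph{system} is obtained by adding to the $c_j$ one $\beta$ curve in each $S_i$, and then translating slightly. Specifically, we list the finitely many systems under consideration in order. We move each curve by a small Hamiltonian with two critical points on that curve, for a time which increases along the list, and then perturb generically. Thus two translates of a curve meet in two points, joined by two thin bigons. For $\eps\in\{\lambda,0,1\}^\ell$, let $\be_\eps$ be the system with $\beta_{\eps_i}$ in $S_i$. We list these in an order which refines the product order.

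Let $\al$ be an attaching system for the other side of the splitting which misses the $N_i$. Then $(\Sigma,\al,\be_{(0,\dots,0)})$, with the points $w_i,z_i$, is a diagram for the link $L$. For $\ul=(\lambda,\dots,\lambda)$, the diagram $(\Sigma,\al,\be_{\ul})$ represents $Y_\Lambda(L)$.

Finally we isotope $\al$. Each side of each $\alpha$ curve faces a component of $\Sigma-\al$, which contains one $N_i$. From that side, push out a thin finger which travels to $N_i$ and winds a little more than once around it, inside a very thin collar.

\begin{lemma}\label{lem:adm}
Let $P\geq0$ be a periodic domain for $\al$ and some systems. Suppose that, for each $i$, it vanishes at a point of $N_i$ outside the thin strips between translates. Then $\partial P$ contains no $\alpha$ curve. Suppose further that, in each $S_i$, the vertical curves in $\partial P$ are all unprimed or all primed. Then $P=0$.
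\end{lemma}

\begin{proof}
Let an $\alpha$ curve have coefficient $a$ in $\partial P$. Its two fingers pass next to quadrants on which $P$ vanishes. The multiplicities inside the fingers at those places are $a$ and $-a$, so $a=0$.

Under the further hypothesis, $P$ vanishes at $w_i$ or at $z_i$. Outside the thin strips, its restriction to $S_i$ is then a multiple of $b-b'$, where $b,b'$ are the two bigons of the type which misses that point. Since $b-b'$ takes both signs, the multiple is zero. Hence $P$ is supported in the thin strips.

Across a bundle of translates, the multiplicities of $P$ are partial sums of coefficients whose total is zero. Beyond their crossing points the translates appear in the opposite order, which negates these partial sums. Therefore they all vanish.
\end{proof}

We use the lemma through the following observation. Among infinitely many non-negative domains with the same corners, two are comparable, and their difference is a non-zero periodic domain $P\geq0$.

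\subsection{Coefficients}\label{subsec:coeff}

Put $E_\lambda=\Z[U]$. We regard $E_\lambda$, $E_0$ and $E_1$ as subrings of $\Z[U^{\pm1},T^{\pm1}]$, by setting $\cV=T$ and $\cU=UT^{-1}$. Thus $U^eT^s\in E_0$ if and only if $e\geq0$ and $e+s\geq0$. In these terms $\sigma$ is the identity, and $\tau$ is the $U$-linear map with $\tau(T^s)=U^sT^s$.

The \emph{jump} of a domain across a vertical curve is the change in its multiplicity on crossing that curve along $K$, in the direction of increasing $x$. In each $S_i$ we have:
\begin{align}
&\text{the jumps across the curves of kind $0$ add up to $n_z-n_w$;}\label{eq:jump1}\\
&\text{if $\al$ is not involved, all the jumps add up to zero.}\label{eq:jump2}
\end{align}

Give each system a local system which is a tensor product over $i$. The $i$th factor is $\Z[U_i^{\pm1}]$ if the curve in $S_i$ has kind $\lambda$. Otherwise it is $\Z[U_i^{\pm1},T_i^{\pm1}]$, with holonomy $T_i$ raised to the jump. The local system on $\T_\alpha$ is trivial.

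A morphism is a sum of pairs $\lr{\x,\varphi}$, where $\x$ is an intersection point and $\varphi$ is a map of fibers which is linear in the $U_i$. In multi-index notation,
\begin{gather*}
\m_k(\lr{\x_1,\varphi_1},\dots,\lr{\x_k,\varphi_k})=\sum_{\y,\,\psi}\#\psi\cdot\lr{\y,\wt(\psi)},\\
\wt(\psi)=U^{n_\w(\psi)}\,T^{\nu^{(k)}}\varphi_k\,T^{\nu^{(k-1)}}\cdots\varphi_1\,T^{\nu^{(0)}},
\end{gather*}
where $\nu^{(j)}\in\Z^\ell$ records the jumps across the $j$th system. Weights are multiplicative under splicing, and a boundary degeneration containing $w_i$ has weight $U_i$. Thus \eqref{eq:Ainf} holds whenever the sums converge.

For a system $\ga$ whose curves have kinds $\eps$, let $CF(\al,\ga)$ be the $(U_1,\dots,U_\ell)$-adic completion of the free module over $E_\eps=\bigotimes_i E_{\eps_i}$ generated by $\T_\alpha\cap\T_\gamma$. Write $A_\eps=CF(\al,\be_\eps)$. By \eqref{eq:jump1}, a disk has weight $\cU_i^{n_{w_i}}\cV_i^{n_{z_i}}$ in each slot with $\eps_i=0$. So for $\eps\in\{0,1\}^\ell$ these are the complexes of the introduction, while $A_{\ul}$ is the complex of $Y_\Lambda(L)$.

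\subsection{Gradings and small polygons}\label{subsec:small}

We assign degrees to the intersection points of an ordered pair of curves in a slot. Of two points joined by bigons, the input has degree $0$ and the output has degree $1$. The point in (kind $\lambda$, vertical) has degree $0$, and the point in (vertical, kind $\lambda$) has degree $1$. The degree of $\x\in\T_\gamma\cap\T_{\gamma'}$ is the sum over all slots. Once a type is chosen in each slot where the curves have kinds $0$ and $1$, there is a unique point of least degree. We call it the \emph{top point}.

Call a sequence of systems, with chosen corners, \emph{coherent} if two conditions hold in each $S_i$. The vertical curves must be cyclically consecutive, and all corners between a curve of kind $0$ and a curve of kind $1$ must have the same type. Put $p_i=z_i$ if that type is $\tau$, and $p_i=w_i$ otherwise. Write $n_\p=\sum n_{p_i}$. If all the curves in $S_i$ are vertical and there are exactly two such corners, of different types, then there is no polygon at all. This is because its boundary would have non-zero intersection number with a meridian.

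\begin{lemma}\label{lem:index}
For a coherent sequence, every class $\psi$ satisfies
\[
\mu(\psi)=\deg\y-\sum_j\deg\x_j+2n_\p(\psi).
\]
\end{lemma}

\begin{proof}
Let $B_i$ be the component of the complement of the first system which contains $w_i$. Adding $B_i$ to $\psi$ raises both sides by two. So we may assume that all $n_{w_i}(\psi)=0$. Then $\psi$ is supported in the slots, and its index is the sum of the indices of its pieces \cite{Sar}. It therefore suffices to prove the formula for domains in a closed torus. (An annular slot may be embedded in a torus.)

Join the corners by arcs which avoid $K$. The resulting loop can be made contractible in the annulus complementary to $K$. If there is a curve of kind $\lambda$, we achieve this by adjusting the arc on that curve. Otherwise it holds because the types agree. The loop then bounds a map of a disk with $n_w=n_z=0$. For this map the formula is the usual index formula for graded curves in a flat torus.

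Any other domain differs from this one by a periodic domain. By coherence, the periodic domains are generated by the torus itself and by differences $b-b'$ of the two bigons at a corner. The torus adds two to both sides. The bigons $b$ and $b'$ both have index one and miss $p_i$, so $b-b'$ changes neither side.
\end{proof}

\begin{lemma}\label{lem:cycle}
Let $\x$ be a top point for two systems. Every index one class with input $\x$ has $n_\p=0$. The signed count of such classes from $\x$ to any given point is zero.
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{lem:index}, since only classes with $\psi\ge0$ are counted. Suppose that exactly one of the two curves has kind $\lambda$ in $r$ of the slots. With the basepoints $\p$, the two systems form a weakly admissible diagram for $\#^{g-r}(S^1\times S^2)$. The points with the same types as $\x$ make up one $\SpinC$ class, which is torsion by Lemma~\ref{lem:index}. There are $2^{d-r}$ of these points. By (F3), this is also the rank of the homology. Hence the differential vanishes.
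\end{proof}

\begin{lemma}\label{lem:triangle}
Consider three systems, in order, such that the curves in each slot are of one of the following forms:
\begin{enumerate}
\item[(a)] three translates of one curve;
\item[(b)] two consecutive translates of one unprimed curve, preceded by an unprimed curve of smaller kind or followed by one of larger kind;
\item[(c)] $(\beta_\lambda,\beta_0,\beta_1)$, $(\beta_0,\beta_1,\beta_\lambda)$ or $(\beta_\lambda,\beta_0',\beta_1')$;
\item[(d)] $(\beta_\lambda,\beta_0,\beta_\lambda)$, $(\beta_\lambda,\beta_1,\beta_\lambda)$, $(\beta_0,\beta_\lambda,\beta_0')$ or $(\beta_1,\beta_\lambda,\beta_1')$.
\end{enumerate}
Take top points as the inputs. Let the output have degree one in the slots of form {\rm(d)}, and be the top point of the corresponding types elsewhere. Then there is exactly one class $\psi\geq0$ with $n_\p(\psi)=0$. It has index zero and $\#\psi=\pm1$. It misses all the $w_i$ and $z_i$, and in the slots of forms {\rm(c)} and {\rm(d)} it misses $K$.
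\end{lemma}

\begin{proof}
In case (a), the three points of degree zero are the vertices of a small triangle. In each of the other cases, two of the curves bound a bigon $b$ which is cut by the third curve at the prescribed corners. One of the resulting pieces is an embedded triangle with those corners. In (b), $b$ is thin. In (c) and (d), the triangle misses $K$; for (c) this follows from our choice of orientation. Let $\psi$ be the union of these triangles. By (F1), $\#\psi=\pm1$.

Any other class with $n_\p=0$ has the form $\psi+P$, with $P$ periodic. The restriction of $P$ to $S_i$ is determined by its boundary in $S_i$.

In case (b), if the curves of kind $0$ have non-zero total coefficient, then $P$ is negative somewhere outside the thin strips. Apart from this possibility, in cases (b)--(d) we have $P=k(b-b')$, where $b'$ is the other bigon with the same corners. If $k>0$, then $\psi+P$ is negative on $b'$. If $k<0$, it is negative on the other piece of $b$.

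In case (a), a non-zero $P$ is negative somewhere away from the small triangle, as in the proof of Lemma~\ref{lem:adm}. So $\psi+P\geq0$ forces $P$ to vanish on every $S_i$. The argument for (a) then applies to the annular slots.
\end{proof}

Let $\eps<\eps'$, and choose a type for each $i$ with $(\eps_i,\eps_i')=(0,1)$. The corresponding \emph{basic morphism} from $\be_\eps$ to $\be_{\eps'}$ is $\pm\lr{\x,\bigotimes\varphi_i}$. Here $\x$ is the top point, which has degree zero. The map $\varphi_i$ is the identity if $\eps_i=\eps_i'$, the inclusion if $\eps_i=\lambda$, and $\sigma$ or $\tau$ according to the type otherwise.

Consider a polygon whose inputs are basic morphisms, possibly preceded by an element of $A_\eps$. By \eqref{eq:jump1} and the relation $\tau T=UT\tau$, its weight in $S_i$ is
\begin{equation}\label{eq:weight}
U^{n_{p_i}}\,T^{\nu}\varphi .
\end{equation}
Here $\nu$ is the total jump, $\varphi$ is the composite of the maps $\varphi_i$, and $p_i$ is $z_i$ if $\tau$ occurs and $w_i$ otherwise. If the last curve has kind $0$, this equals $\cU^{n_w}\cV^{n_z}\varphi$.

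In all cases the weight carries $E_\eps$ into $E_{\eps'}$, and is divisible by $U_i^{\min(n_{w_i},n_{z_i})}$. By Lemma~\ref{lem:adm}, only finitely many classes contribute modulo any power of $(U_1,\dots,U_\ell)$. So these polygon counts define continuous $\cR$-linear maps between the $A_\eps$.

\begin{lemma}\label{lem:basic}
Basic morphisms are cycles. The product $\m_2$ of two composable basic morphisms is the basic morphism with the corresponding types, up to sign. For $k\geq3$, the operation $\m_k$ vanishes on basic morphisms.
\end{lemma}

\begin{proof}
By \eqref{eq:jump2} and \eqref{eq:weight}, a class with $n_\p=0$ has weight $\varphi$. The first claim is then Lemma~\ref{lem:cycle}. By Lemma~\ref{lem:index}, a non-negative class has index $\deg\y+2n_\p\geq0$. This excludes $k\geq3$. For $k=2$ it forces $\y$ to be the top point and $n_\p=0$, and Lemma~\ref{lem:triangle} applies.
\end{proof}

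The definitions and conclusions above apply equally if $(\beta_0,\beta_1)$ is replaced by $(\beta_0',\beta_1')$ in one slot. We also need isotopy invariance, in the following form.

\begin{lemma}\label{lem:isotopy}
Let $\ga$ and $\ga'$ be systems whose curves have the same kinds, and let $\Theta$ be their top point. Then $\m_2(\,\cdot\,,\lr{\Theta,\id})\colon CF(\al,\ga)\to CF(\al,\ga')$ is a chain homotopy equivalence.
\end{lemma}

\begin{proof}
The two systems are isotopic in the complement of all the $w_i$ and $z_i$, and we follow the standard argument of \cite[Section 9]{OSdisk}. The product of top points is again a top point, up to sign. So, after composing with the map back to a small translate of $\ga$, and likewise for $\ga'$, we may assume that $\ga'$ is a small translate of $\ga$.

By Subsection~\ref{subsec:complexes}, it suffices to obtain a quasi-isomorphism modulo the $U_i$. The map is linear over $E_\eps$. The exact sequence
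\[
0\to\Z[\cU,\cV]/(\cU\cV)\to\Z[\cU]\oplus\Z[\cV]\to\Z\to0
\]
allows us also to set one or both of $\cU_i,\cV_i$ to zero, for each $i$ with $\eps_i=0$. Now only classes with $n_\p=0$ are counted, for a fixed choice of $p_i\in\{w_i,z_i\}$. By Lemma~\ref{lem:adm} there is an area filtration. The map takes each generator to a unit multiple of the nearest generator, plus lower terms. It is therefore an isomorphism.
\end{proof}

\section{An exact triangle for surgeries}\label{sec:exact}

Fix $i$, and fix kinds $\eps_j$ for all $j\neq i$. Let $\ga_1,\ga_2,\ga_3$ be the systems $\be_\eps$ with $\eps_i=\lambda,0,1$ respectively, and put $C_j=CF(\al,\ga_j)$.

Let $a_1$ be a basic morphism from $\ga_1$ to $\ga_2$. Let $a_2^\sigma$ and $a_2^\tau$ be basic morphisms of the two types from $\ga_2$ to $\ga_3$. By Lemma~\ref{lem:basic}, we can choose their signs so that
\begin{equation}\label{eq:sign}
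\m_2(a_1,a_2^\sigma)=\m_2(a_1,a_2^\tau).
\end{equation}
Put $a_2=a_2^\sigma-a_2^\tau$, and orient the tori so that $a_1$ and $a_2$ are odd.

\begin{theorem}\label{thm:exact}
Let $M$ be the mapping cone of $\m_2(\,\cdot\,,a_2)\colon C_2\to C_3$. Then
\[
\Phi\colon C_1\to M,\qquad\Phi(\xi)=\bigl(\m_2(\xi,a_1),\,\m_3(\xi,a_1,a_2)\bigr)
\]
is a chain homotopy equivalence over $\cR$.
\end{theorem}

For the proof we continue the sequence. Let $\ga_4,\ga_5,\ga_6$ have the curves $\beta_\lambda,\beta_0',\beta_1'$ in $S_i$, and further translates of the same curves as before in all other slots. Define $C_4,C_5,C_6$ accordingly, and define $a_4$ and $a_5=a_5^\sigma-a_5^\tau$ in the same way as $a_1$ and $a_2$.

Let $\Pi$ be the map which takes the coefficient of $T_i^0$. Let $a_3$ be the morphism from $\ga_3$ to $\ga_4$ given by the top point and $\Pi$. Orient the new tori so that $a_3,a_4,a_5$ are odd.

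For the rest of this section we drop the index $i$. We write $\nu_0,\nu_1,\nu_0',\nu_1'$ for the jumps across $\beta_0,\beta_1,\beta_0',\beta_1'$, and take a jump to be zero if its curve is absent. In the other slots, the weights are still given by \eqref{eq:weight}.

\subsection{Convergence}

\begin{lemma}\label{lem:converge}
Let $a_j,\dots,a_k$ be a run of at most three consecutive morphisms which includes $a_3$. Then $\m(\,\cdot\,,a_j,\dots,a_k)$ is a well-defined map $C_j\to C_{k+1}$, and the relations \eqref{eq:Ainf} hold for it.
\end{lemma}

\begin{proof}
Take as input a generator times $T^s$, where $s=0$ if $j=1$. If $j=2$, multiply by $U^{\max(0,-s)}$ to obtain a basis element of $E_0$. Because of $\Pi$, a class contributes only if
\begin{equation}\label{eq:constraint}
\nu_0+\nu_1=-s.
\end{equation}
Let $t=1$ if $a_2^\tau$ is used, and $t=0$ otherwise. Define $t'$ in the same way for $a_5^\tau$. The output is $U^eT^{\nu_0'+\nu_1'}$, where
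\[
e=n_w+t(\nu_0+s)+t'\nu_0'+\begin{cases}\max(0,-s)&\text{if }j=2,\\0&\text{otherwise.}\end{cases}
\]
In particular $e\geq n_w+t\nu_0+t'\nu_0'$.

The polygon has no corner in $N$, so its multiplicities on the four quadrants are
\[
n_w,\qquad n_w+\nu_0,\qquad n_w+\nu_0',\qquad n_w+\nu_0+\nu_0'.
\]
Let $q\geq0$ be the least of them. Then $e\geq q$. If the target has kind $0$, then $t'=\nu_1'=0$, and also $e+\nu_0'\geq q$. So the output lies in $U^q$ times the target module.

It remains to show that only finitely many non-negative classes, of any index, satisfy \eqref{eq:constraint} and have bounded $q$ and bounded $\min(n_{w_r},n_{z_r})$ for $r\neq i$. Otherwise there is a non-zero periodic domain $P\geq0$ which vanishes at a point of each $N_r$, including $N$, and has $\nu_0+\nu_1=0$. By Lemma~\ref{lem:adm}, $\partial P$ contains no $\alpha$ curve. Then $\nu_0'+\nu_1'=0$ by \eqref{eq:jump2}. The run is too short to involve both $\beta_0$ and $\beta_1'$. Hence $\nu_0=\nu_1=0$ or $\nu_0'=\nu_1'=0$. Now Lemma~\ref{lem:adm} gives $P=0$, a contradiction.
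\end{proof}

The same finiteness argument applies to polygons which do not involve $\al$.

\subsection{Triangles and quadrilaterals}

Let $\Theta_j$ be the top point for $(\ga_j,\ga_{j+3})$. Let $\Theta_j^-$ be the point which differs from it only in $S_i$. There are exactly two non-negative index one classes from $\Theta_j$ to $\Theta_j^-$, namely the two embedded bigons in $S_i$. They have opposite signs, by Lemma~\ref{lem:cycle}.

\begin{prop}\label{prop:key}
We have $\m_1(a_j)=0$ for $1\le j\le5$, and $\m_2(a_j,a_{j+1})=0$ for $1\le j\le4$. For $j=1,2,3$,
\[
\m_3(a_j,a_{j+1},a_{j+2})=\pm\lr{\Theta_j,\id}.
\]
\end{prop}

\begin{proof}
The morphism $a_3$ is a cycle by Lemma~\ref{lem:cycle}, since every class counted there has weight $\Pi$. The other $a_j$, and each of their summands, are cycles by Lemma~\ref{lem:basic}.

The products $\m_2(a_1,a_2)$ and $\m_2(a_4,a_5)$ vanish by \eqref{eq:sign}. The product $\m_2(a_3,a_4)$ vanishes because $\beta_1$ and $\beta_0'$ are disjoint. Let $\y$ be the top point for $(\ga_2,\ga_4)$. Since $\Pi\sigma=\Pi\tau=\Pi$, Lemmas~\ref{lem:index} and~\ref{lem:triangle} show that $\m_2(a_2^\sigma,a_3)$ and $\m_2(a_2^\tau,a_3)$ are each $\pm\lr{\y,\Pi}$. Thus
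\[
\m_2(a_2,a_3)=\kappa\lr{\y,\Pi}
\]
for some $\kappa\in\Z$.

The three sequences of four systems are coherent, and in each case the degrees of the inputs add up to one. By Lemma~\ref{lem:index}, a non-negative quadrilateral of index $-1$ has output $\Theta_j$ and $n_\p=0$.

\medskip\noindent\emph{The case $j=1$, and the vanishing of $\kappa$.}
Temporarily twist $\ga_1$ by a further variable $t$, which records the multiplicity of the boundary at a point of its curve $\beta_\lambda$ in $S_i$. The morphism $a_1$ remains a cycle, because its bigons have no boundary in $S_i$. We have $\m_3(a_1,a_2,a_3)=c(t)\lr{\Theta_1,\id}$ for a Laurent polynomial $c(t)$.

In the relation
\[
\m_1\m_3(a_1,a_2,a_3)+\m_2(\m_2(a_1,a_2),a_3)+\m_2(a_1,\m_2(a_2,a_3))=0,
\]
consider the coefficient of $\Theta_1^-$. We compute each term up to a unit $\pm t^k$.

The first term is $(1-t)c(t)$. The two triangles in $\m_2(a_1,a_2)$ cancel when $t=1$, and their boundaries on $\beta_\lambda$ differ by the whole circle. So $\m_2(a_1,a_2)$ is $1-t$ times a basic morphism, and the second term is $1-t$ by Lemma~\ref{lem:triangle}(d). By the same lemma, the third term is $\kappa$.

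Setting $t=1$ gives $\kappa=0$. Then $c(t)$ is a unit, so $c(1)=\pm1$.

\medskip\noindent\emph{The cases $j=2,3$.}
Separate the two types in $a_2$ (if $j=2$) or in $a_5$ (if $j=3$). Apply the weight of a contributing quadrilateral to $T^s$. By \eqref{eq:jump1}, \eqref{eq:jump2} and \eqref{eq:constraint}, the result is $U^{n_w}T^s$ for type $\sigma$, and $U^{n_z}T^s$ for type $\tau$. In both cases it is $T^s$, as $n_\p=0$. Therefore
\[
\m_3(a_j,a_{j+1},a_{j+2})=\lr{\Theta_j,\varphi^\sigma-\varphi^\tau},
\]
where $\varphi^\sigma(T^s)=c^\sigma_sT^s$ and $\varphi^\tau(T^s)=c_s^\tau T^s$ for some integers $c_s^\sigma,c_s^\tau$.

Exactly one of the two bigons from $\Theta_j$ to $\Theta_j^-$ meets $K$. So the coefficient of $\Theta_j^-$ in $\m_1\lr{\Theta_j,\varphi}$ is
\begin{equation}\label{eq:difference}
\pm(\varphi-T^{-e}\varphi\,T^{e}),
\end{equation}
where $e=\pm1$ is fixed. We now make three observations.

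(i) \emph{The difference $c^\sigma_s-c^\tau_s$ is independent of $s$.} All the products $\m_2(a_k,a_{k+1})$ vanish, so $\m_3(a_j,a_{j+1},a_{j+2})$ is a cycle. Now apply \eqref{eq:difference}.

(ii) \emph{The difference $c^\sigma_s-c^\sigma_{s+e}$ is $\pm1$ for $s=0$, and is zero otherwise.} Apply \eqref{eq:Ainf} with only the type $\sigma$ summand. Since $\m_2(a_3,a_4)=0$, we obtain
\[
\m_1\lr{\Theta_j,\varphi^\sigma}=\begin{cases}-\m_2(\m_2(a_2^\sigma,a_3),a_4)&\text{if }j=2,\\-\m_2(a_3,\m_2(a_4,a_5^\sigma))&\text{if }j=3.\end{cases}
\]
By parts (c) and (d) of Lemma~\ref{lem:triangle}, the coefficient of $\Theta_j^-$ on the right is $\pm\Pi$. Compare this with \eqref{eq:difference}.

(iii) \emph{We have $c^\sigma_s=0$ for $s<-1$, and $c^\tau_s=0$ for $s>1$.} If $j=2$, then $\nu_0'=s$, and we look at the crossing of $\beta_0$ and $\beta_0'$ near $K$. If $j=3$, then $\nu_1=-s$, and we look at the crossing of $\beta_1$ and $\beta_1'$ near $K$. Two opposite regions at the crossing contain $w$ and $z$.

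From the region of $w$, cross only $\beta_0'$ (if $j=2$) or only $\beta_1$ (if $j=3$). This changes the multiplicity by $s$, with an error of at most one, since the crossing may be a corner. Doing the same from the region of $z$ changes the multiplicity by $-s$, with an error of at most one. For type $\sigma$ we have $n_w=0$, so positivity gives $s\geq-1$. For type $\tau$ we have $n_z=0$, so $s\leq1$.

By (ii) and (iii), for all large $s$ we have $c_s^\sigma=\pm1$ and $c^\tau_s=0$. By (i), $\varphi^\sigma-\varphi^\tau=\pm\id$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:exact}}\label{subsec:completion}

Write $\partial=\m_1$, and put
\[
f_j=\m_2(\,\cdot\,,a_j),\quad H_j=\m_3(\,\cdot\,,a_j,a_{j+1}),\quad G_j=\m_4(\,\cdot\,,a_j,a_{j+1},a_{j+2}).
\]
All the $a_j$ are odd. So \eqref{eq:Ainf} and Proposition~\ref{prop:key} give
\begin{gather*}
\partial f_j+f_j\partial=0,\qquad\partial H_j+H_j\partial+f_{j+1}f_j=0,\\
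\partial G_j+G_j\partial+f_{j+2}H_j+H_{j+1}f_j=J_j,
\end{gather*}
where $J_j=\pm\m_2(\,\cdot\,,\lr{\Theta_j,\id})$. By Lemma~\ref{lem:isotopy}, each $J_j$ is a homotopy equivalence.

The differential on $M$ is $(\xi,\zeta)\mapsto(\partial\xi,f_2\xi+\partial\zeta)$. Let $M'$ be the cone of $f_5$. We have chain maps
\[
C_1\xrightarrow{\ \Phi\ }M\xrightarrow{\ \Psi\ }C_4\xrightarrow{\ \Phi'\ }M',
\]
where $\Psi(\xi,\zeta)=H_2\xi+f_3\zeta$ and $\Phi'=(f_4,H_4)$. The composite $\Psi\Phi$ is homotopic to $J_1$, by means of $G_1$.

Define $S\colon M\to M'$ by $S(\xi,\zeta)=(G_2\xi+H_3\zeta,\,G_3\zeta)$. The relations above give
\[
(\Phi'\Psi+\partial_{M'}S+S\partial_M)(\xi,\zeta)=(J_2\xi,\;Q\xi+J_3\zeta),
\]
where $Q=H_4H_2+f_5G_2+G_3f_2$. This triangular map is a homotopy equivalence. Since both $\Psi\Phi$ and $\Phi'\Psi$ are homotopy equivalences, so are $\Psi$ and $\Phi$.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

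\subsection{The surgery complex}

We first choose signs on the whole cube $\{\lambda,0,1\}^\ell$. Put $|\lambda|=0$, $|0|=1$, $|1|=2$ and $|\eps|=\sum|\eps_i|$. An \emph{edge} is a pair $\eps<\eps'$ with $|\eps'|=|\eps|+1$, together with a type if the coordinate changes from $0$ to $1$.

For each $\eps\neq\ul$, choose a basic morphism $u_\eps$ from $\be_{\ul}$ to $\be_\eps$. Orient the tori so that $u_\eps$ has the parity of $|\eps|$. For an edge $e$ from $\eps$ to $\eps'$, let $\theta_e$ be the basic morphism whose sign is determined by
\[
\m_2(u_\eps,\theta_e)=u_{\eps'}.
\]
If $\eps=\ul$, put $\theta_e=u_{\eps'}$ instead. This makes sense by Lemma~\ref{lem:basic}, and every $\theta_e$ is odd.

\begin{lemma}\label{lem:squares}
Let $e,e'$ be consecutive edges leading from $\eps$ to $\eps''$. Then $\m_2(\theta_e,\theta_{e'})$ depends only on $\eps$, $\eps''$, and the types used in those coordinates with $(\eps_i,\eps_i'')=(0,1)$.
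\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}, the product is determined up to sign by these data. If $\eps=\ul$, it equals $u_{\eps''}$. Otherwise, \eqref{eq:Ainf} and Lemma~\ref{lem:basic} give
\[
\m_2(u_\eps,\m_2(\theta_e,\theta_{e'}))=(-1)^{|\eps|}\,\m_2(\m_2(u_\eps,\theta_e),\theta_{e'})=(-1)^{|\eps|}u_{\eps''},
\]
which determines the sign.
\end{proof}

If $e$ starts at $\eps$ and changes the $i$th coordinate, let $s(e)=|\eps_1|+\dots+|\eps_{i-1}|$, plus one if $e$ has type $\tau$. Put
\[
\delta=\sum_e(-1)^{s(e)}\theta_e.
\]
Then $\m_2(\delta,\delta)=0$, by Lemma~\ref{lem:squares}. Indeed, the two ways around a square carry opposite signs, and so do the two paths $\lambda\to0\to1$ in a single coordinate. The other $\m_k(\delta,\dots,\delta)$ vanish by Lemma~\ref{lem:basic}. Hence \eqref{eq:Ainf} shows that
\[
D(\xi)=\sum_{k\geq0}\m_{k+1}(\xi,\underbrace{\delta,\dots,\delta}_{k})
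\]
is a differential on $\mathbb Y=\bigoplus_{\eps\in\{\lambda,0,1\}^\ell}A_\eps$.

We define $\X(L,\Lambda)$ to be the subcomplex of $\mathbb Y$ in which all $\eps_i\in\{0,1\}$. The map $D^o_{\eps,\eps'}$ of the introduction is the part of $D$ which comes from paths of edges from $\eps$ to $\eps'$ with types $o$. It is semilinear by \eqref{eq:weight}.

\subsection{The homotopy equivalence}\label{subsec:equiv}

For $0\leq k\leq\ell$, let $\X_k$ be the subquotient of $\mathbb Y$ in which $\eps_1,\dots,\eps_k\in\{0,1\}$ and the remaining coordinates are $\lambda$. Thus $\X_0=A_{\ul}$ and $\X_\ell=\X(L,\Lambda)$.

The part of $D$ leading from $\X_{k-1}$ to $\X_k$ is a chain map $\Phi_k$. Filter its mapping cone by the coordinates $\eps_1,\dots,\eps_{k-1}$. Each quotient consists of three vertices which differ only in the $k$th coordinate. Its morphisms satisfy \eqref{eq:sign}, by Lemma~\ref{lem:squares}. So it is the mapping cone of a map $\Phi$ as in Theorem~\ref{thm:exact}, and is contractible.

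It follows that each $\Phi_k$ is a homotopy equivalence over $\cR$. Hence so is
\[
\Phi_\ell\circ\dots\circ\Phi_1\colon A_{\ul}\longrightarrow\X(L,\Lambda).
\]

\subsection{$\SpinC$ structures}

Consider generators $\y T^s$ and $\y'T^{s'}$ of $\mathbb Y$, at any two vertices, where $s,s'\in\Z^\ell$ and powers of the $U_i$ are ignored. Join $\y$ to $\y'$ along the $\alpha$ curves. Return by one path in each slot, which in $S_i$ crosses $K$ algebraically $s_i'-s_i$ times. Here crossings are counted with the sign convention which, for the boundary of a domain, gives the jump. We obtain a well-defined class in
\[
H_1(\Sigma)/\lr{\al,\be_{\ul}}\cong H_1(Y_\Lambda(L)),
\]
and it is additive under composition.

The maps $\sigma$ and $\tau$ preserve the exponent of $T$. So if a polygon carries the first generator to the second, its boundary shows that this class vanishes. Thus $\mathbb Y$ splits as a sum of complexes indexed by an affine space over $H_1(Y_\Lambda(L))$. On $A_{\ul}$ this is the usual splitting by $\SpinC$ structures. The maps $\Phi_k$ are components of $D$, so they preserve the splitting.

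This proves part (1) of Theorem~\ref{thm:main}. Part (2) follows from (F2), because a homotopy equivalence over $\Z[[U]]$ remains one after tensoring with $\mathcal T^+$ or with $\Z[[U]]/U$.

\subsection{Maps induced by cobordisms}

In the notation of Section~\ref{sec:exact}, the triple $(\al,\ga_3,\ga_4)$ describes the two-handle attached along $K_i$. The map $f_3$ counts triangles in this triple, with the top point as second input. On a generator times $T_i^s$, it counts those with $\nu_1=-s$. Identify $C_4$ with $C_1$ by the equivalence $J_1$, and call the resulting map $C_3\to C_1$ the \emph{two-handle map}.

Two triangles with the same input and the same $\nu_1$ determine the same $\SpinC$ structure on the cobordism. Indeed, up to disks at the output and thin periodic domains, they differ by a domain which is periodic for $(\al,\ga_4)$. So the two-handle map assembles the usual cobordism maps, with the powers of $T_i$ keeping track of the $\SpinC$ structures, as the subscript of $B^+_s$ does in \cite{OSint}.

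Let $B_k\subset\X_k$ be the vertex whose first $k$ coordinates are $1$, and let $\iota_k$ be its inclusion. Let $F_k\colon B_k\to B_{k-1}$ be the two-handle map for $K_k$. The following is the precise form of part (3) of Theorem~\ref{thm:main}.

\begin{theorem}
The inclusion $\iota_\ell\colon A_{(1,\dots,1)}\to\X(L,\Lambda)$ is chain homotopic, up to sign, to $(\Phi_\ell\circ\dots\circ\Phi_1)\circ(F_1\circ\dots\circ F_\ell)$.
\end{theorem}

\begin{proof}
In Subsection~\ref{subsec:completion} we saw that $J_1^{-1}\Psi$ is a homotopy inverse of $\Phi$. The restriction of $\Psi$ to $C_3$ is $f_3$. Hence the inclusion $C_3\to M$ is homotopic to $\Phi\circ J_1^{-1}f_3$.

Apply this with $i=k$ and $C_1=B_{k-1}$. Then $M$ is a subcomplex of $\X_k$, and $\Phi$ is the restriction of $\Phi_k$. We obtain $\iota_k\simeq\pm\Phi_k\circ\iota_{k-1}\circ F_k$. Since $\iota_0$ is the identity, the result follows by induction.
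\end{proof}

\subsection{Generalizations}

A rational surgery on a link is an integral surgery on the larger link obtained by adding chains of meridians. So Theorem~\ref{thm:main} applies to all Dehn surgeries.

The proof of part (1) also allows twisted coefficients. Let $G\subset H_1(\Sigma)$ be the span of the $\alpha$ curves, and give $\T_\alpha$ the local system $\Z[G]$ which records the $\alpha$ boundary of a polygon. Boundary degenerations have trivial holonomy, and Proposition~\ref{prop:key} does not involve $\al$. The argument therefore goes through over $\Z[G]$. Since $H_2(Y_\Lambda(L))$ is a direct summand of $G$, this gives the formula for the totally twisted $\ell$-pointed complex.

\section{Sample calculations}\label{sec:examples}

We check the formula on two diagrams of genus one, where $\Sigma=\R^2/\Z^2$. We omit the finger moves, whose only purpose is to ensure convergence. A hat over a ring denotes $U$-adic completion.

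\subsection{Zero-surgery on the unknot}

Let $\alpha$ be a translate of $\beta_\lambda$. Then $K$ is the zero-framed unknot in $S^3$, and $A_0=\widehat E_0$ and $A_1=\widehat E_1$ have zero differential. By \eqref{eq:sign}, the edge map is $\pm(\sigma-\tau)$. On the part with exponent $T^s$, it is multiplication by $\pm(1-U^{|s|})$ on $\Z[[U]]$. This is invertible for $s\neq0$ and zero for $s=0$. So the homology is $\Z[[U]]^2$, as it should be for $S^1\times S^2$. The map $\sigma+\tau$, which has the same reduction modulo $2$, would give $\Z[[U]]/2$ instead.

\subsection{A homologically essential knot}

Let $\alpha$ be a translate of $\beta_1$. Then $K$ is $S^1\times\{\mathrm{pt}\}$ in $S^1\times S^2$. By Lemma~\ref{lem:cycle}, $A_1$ is the cone of $1-T$ on $\widehat E_1$. Similarly, $A_0$ is the sum of the cones of $1-\cV$ and $1-\cU$ on $\widehat E_0$, generated by the points of types $\sigma$ and $\tau$ respectively. Each of these three cones has homology $\Z[[U]]$. The edge map carries the homology of either summand of $A_0$ isomorphically onto $H_*(A_1)$. Hence $H_*(\X)\cong\Z[[U]]$, in agreement with the fact that the surgery is $S^3$.

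\end{document}
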